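\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lsa}{\lessapprox}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Uniform Additive Energy estimates for curves in complex algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finite set $A$ on an algebraic curve generating a commutative complex algebraic group of dimension $d$ has $s$-fold additive energy $O(|A|^{s+\varepsilon})$ for all $s\le d(d+1)/2$. The bound is uniform over curves and groups of bounded complexity, and in this generality the range of $s$ is optimal. The proof combines a decomposition of $\C$, on whose pieces the Wronskians of the curve behave like monomials, with a decoupling inequality for complex curves whose loss depends only on the number of caps.
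\end{abstract}

\section{Introduction and Main Results}

Let $G$ be a connected commutative algebraic group over $\C$ of dimension $d$, written additively, and let $V\subset G$ be an irreducible algebraic curve. We say that $V$ \emph{generates} $G$ if it lies in no coset of a proper algebraic subgroup. The $s$-fold additive energy of a finite set $A\subset V$ is
\[
E_s(A):=\#\{(x,y)\in A^s\times A^s:\ x_1+\dots+x_s=y_1+\dots+y_s\}.
\]
We say that $(G,V)$ has \emph{complexity at most $n$} if $G$ is embedded in $\mathbb P^n$ so that $G$, $V$ and the graph of the group law are each a difference of two sets cut out by at most $n$ (multi)homogeneous equations of degree at most $n$. Every pair has finite complexity. For $G=\C^a\times(\C^*)^{d-a}$, the complexity is bounded in terms of $d$ and the degree of $V$. Writing $D:=d(d+1)/2$, our main result is:

\begin{thm}\label{energy}
Suppose that $V$ generates $G$ and that $(G,V)$ has complexity at most $n$. For every integer $s\ge1$ and every $\varepsilon>0$ there is a constant $C=C(n,s,\varepsilon)$ such that every finite set $A\subset V$ satisfies
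\begin{equation}\label{main}
E_s(A)\le C|A|^\varepsilon\left(|A|^s+|A|^{2s-D}\right).
\end{equation}
\end{thm}

Nothing is assumed about the spacing, the heights or the rank of the points of $A$. The first term in \eqref{main} is always needed, because of the diagonal solutions. The second is needed for the points $(t,t^2,\dots,t^d)$, $t=1,\dots,N$, although we do not claim that it is needed for every curve. Specialising to an abelian variety, a torus and a vector group gives the following.

\begin{cor}\label{cor}
In each case below, the number of solutions $(x,y)\in A^s\times A^s$ is bounded by the right side of \eqref{main}, with $C=C(d,s,\varepsilon)$.
\begin{enumerate}
\item[(i)] $A$ is a finite subset of a compact Riemann surface of genus $d\ge1$, and the divisors $x_1+\dots+x_s$ and $y_1+\dots+y_s$ are linearly equivalent.
\item[(ii)] $a_1,\dots,a_d\in\C$ are distinct, $A\subset\C\setminus\{a_1,\dots,a_d\}$ is finite, and $\prod_i(x_i-a_j)=\prod_i(y_i-a_j)$ for $1\le j\le d$.
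\item[(iii)] $A$ is a finite subset of any field of characteristic zero, and $\sum_ix_i^j=\sum_iy_i^j$ for $1\le j\le d$.
\end{enumerate}
In case (ii), the $D$-fold product set of some $A-a_j$ has at least $c(d,\varepsilon)|A|^{(d+1)/2-\varepsilon}$ elements.
\end{cor}

Estimates of this kind have mostly been studied for real curves. For $A=\{1,\dots,N\}$, case (iii) is the main conjecture in Vinogradov's mean value theorem, proved by Bourgain, Demeter and Guth \cite{BDG} and by Wooley \cite{Wooley}, who also treated a fixed number field. For a general set, those methods lose a small power of its diameter. Bourgain and Demeter \cite[Question 2.13]{BD} asked whether, for the parabola, the loss can be made to depend on $|A|$ alone. See \cite{Wooley2} for the same question about integer sets in higher degree. Incidence geometry gave the exponent $7/2$ for $E_3$ on real plane curves \cite{BB,BD,Mudgal}.

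In 2026, Cushman, Demeter and Wu \cite{CDW} obtained $E_3(A)\lesssim|A|^{3+\varepsilon}$ for all strictly convex curves in $\R^2$. Their proof rests on an interlacing property of triples with equal sums, and so on the ordering of $\R$. The energy $E_2$ on real algebraic varieties was treated by Jing and Wu \cite{JW} and by Hu \cite{Hu}, and Lewko \cite{Lewko} has studied the Vinogradov system on subsets of finite fields. In other groups, Forey, Fres\'an and Kowalski \cite{FFK} showed that curves give Sidon sets, up to a symmetry, in their generalised Jacobians. This concerns $s=2$. We know of no earlier bound of the strength of \eqref{main} at $s=D$ for arbitrary sets of complex points, in any dimension $d\ge2$.

Our second result is the analytic input to the first. Identify $[0,1]^2$ with a subset of $\C$. For a curve $\gamma$ in $\C^d$, holomorphic near $[0,1]^2$, put $L_\gamma:=\det(\gamma',\dots,\gamma^{(d)})$. We call $\gamma$ \emph{$H$-admissible} if, on $[0,1]^2$,
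\[
|\gamma^{(j)}|\le H\quad(1\le j\le d+1),\qquad |L_\gamma|\ge H^{-1}.
\]

\begin{thm}\label{dec}
Let $\gamma$ be $H$-admissible, let $p=d(d+1)$ and let $0<\delta\le1$. Let $\Theta$ be a family of disjoint dyadic squares in $[0,1)^2$, possibly of different sizes, each of side at least $\delta$. For $\theta\in\Theta$, let $f_\theta$ be a Schwartz function on $\C^d$ with Fourier support within distance $H\delta^d$ of $\gamma(\theta)$. Then for every $\varepsilon>0$,
\begin{equation}\label{decineq}
\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_p\le C(d,H,\varepsilon)\,(\#\Theta)^\varepsilon\Big(\sum_{\theta\in\Theta}\|f_\theta\|_p^2\Big)^{1/2}.
\end{equation}
\end{thm}

For squares of side $\delta$, and with $\delta^{-\varepsilon}$ in place of $(\#\Theta)^\varepsilon$, this is due to Schippa \cite{Schippa}. That form says nothing about Theorem \ref{energy}, where $\delta$ may be arbitrarily small in terms of $|A|$.

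The passage from Theorem \ref{dec} to Theorem \ref{energy} uses the main idea of Meade \cite{Meade}, who proved uniform convolution and restriction estimates for complex polynomial curves in $\C^3$. He cuts $\C$ into boundedly many convex sets on which the Wronskians of the curve behave like monomials in both modulus and argument, so that iterated integrals built from them have no cancellation. This develops work of Carbery, Ricci and Wright \cite{CRW} and of Dendrinos and Wright \cite{DW}; another approach is due to de Dios Pont \cite{dD}. We carry the idea over from polynomials to abelian integrals, and sum the resulting dyadic pieces by Littlewood--Paley theory, as in \cite{Stovall,Meade}.

To prove Theorem \ref{dec} we follow the ancestors of each square, and record the scales at which the number of squares they contain drops by a fixed factor. If the gaps between these scales stop growing for a while, we run the bilinear iteration of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}, which comes from \cite{Wooley}. Otherwise the gaps grow exponentially. There is then room for a reverse square function estimate, and we split the square function into high and low frequencies as in \cite{GMW}. The use of cardinality as the scale parameter, and the treatment of the high frequencies by cone multipliers and interpolation, also appear in \cite{CDW}.

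We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $X\sim Y$ when also $Y\lesssim X$. In statements about $(G,V)$ the constant may depend on $n$, and in statements about admissible curves it may depend on $d$ and $H$. Fourier transforms on $\C^d$ use the pairing $\operatorname{Re}\sum x_j\xi_j$. Dyadic squares are half-open, those of side $2^{-r}$ have \emph{generation} $r$, and two squares \emph{touch} if their closures meet.

\section{Decomposition of the Curve}

Let $(G,V)$ be as in Theorem \ref{energy}, with $d\ge2$. Call a set or a map \emph{tame} if it is defined over the ordered field $\R$ by a first order formula of length $O(1)$, with arbitrary real parameters. By the Tarski--Seidenberg theorem and cell decomposition \cite[Chapters 2 and 3]{vdD}, a tame set has $O(1)$ connected components. In particular, a finite tame set has $O(1)$ elements.

Let $X$ be the normalisation of the closure of $V$ in $\mathbb P^n$. Let $z$ be a ratio of two homogeneous coordinates which is not constant on $V$, and let $V^\circ$ be the set of points near which $z$ is a holomorphic coordinate on $V$. The set $V\setminus V^\circ$ and the fibres of $z$ in $V^\circ$ are finite and tame. So they have $O(1)$ points, and $z$ has degree $O(1)$ on $X$. For the same reason, the set $Z_0\subset\C$ of values taken fewer than $\deg z$ times on $V^\circ$ has $O(1)$ points. Over $\C\setminus Z_0$ the map $z$ is an unramified covering. We write $x(z)$ for a branch of its inverse.

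The exponential map $\exp:\C^d\cong T_0G\to G$ is a covering homomorphism with discrete kernel $\Lambda$. We may therefore write $x(z)=\exp\gamma(z)$ locally, with $\gamma$ holomorphic. The vector $\gamma'(z)$ is the derivative of $w\mapsto x(w)-x(z)$ at $w=z$, so it is a tame function of the point $x(z)$. Its components are the invariant differentials of $G$ divided by $dz$, and so are rational functions on $X$.

These components are linearly independent. If not, some invariant differential $\omega\ne0$ vanishes on $V$. The Zariski closures of the images of the maps $V^{2k}\to G$, $(x,y)\mapsto\sum(x_i-y_i)$, are irreducible and increase with $k$. They stabilise at an algebraic subgroup, which is $G$ because $V$ generates $G$. So for large $k$ this map is a submersion at some point. But it pulls $\omega$ back to zero, a contradiction.

It follows that none of the Wronskians
\[
L_j:=\det\big(\gamma_i^{(k)}\big)_{1\le i,k\le j},\qquad 1\le j\le d,
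\]
vanishes identically. Each is a tame rational function on $X$, so it is constant or takes every value $O(1)$ times. Let $Z$ consist of $0$, the points of $Z_0$, and the values of $z$ at the zeros of the $L_j$ in $V^\circ$. Then $\#Z\lesssim1$.

\begin{lemma}\label{logder}
Every branch $f$ of one of the $L_j$ satisfies $|f'(z)/f(z)|\lesssim\dist(z,Z)^{-1}$ on $\C\setminus Z$.
\end{lemma}

\emph{Proof:} The function $\log f$ is holomorphic on the disc of radius $\dist(z,Z)$ about $z$. By Bloch's theorem, its image contains a disc of radius $\gtrsim\dist(z,Z)|f'(z)/f(z)|$. If $f$ is not constant, this image contains only $O(1)$ points of each coset of $2\pi i\Z$. So the radius is $O(1)$. \qed

\medskip
We now decompose $\C\setminus Z$, following the decompositions D1 and D2 of \cite{Meade}. For $b\in Z$, intersect the Voronoi cell $\{z:|z-b|=\dist(z,Z)\}$ with one of the four closed quadrants with vertex $b$, and remove $b$. We call the resulting set $B$ a \emph{piece} with centre $b$. There are $O(1)$ pieces, they are convex and tame, and their union is $\C\setminus Z$. Each carries $O(1)$ branches $x$, and for each branch we fix a continuous lift $\gamma$ on $B$.

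Let $0=\rho_0<\rho_1<\dots<\rho_m$ be the distances from $b$ to the points of $Z$, and let $\rho_{m+1}=\infty$. For a large constant $M$, the piece $B$ is covered by
\begin{itemize}
\item the \emph{dyadic annuli} $\rho_i/M\le|z-b|\le M\rho_i$, for $1\le i\le m$;
\item the \emph{gap annuli} $M\rho_i<|z-b|<\rho_{i+1}/M$, for $0\le i\le m$.
\end{itemize}
A gap annulus may contain arbitrarily many dyadic scales. The next lemma separates these scales in frequency.

\begin{lemma}\label{gap}
The constant $M\lesssim1$ can be chosen so that the following holds. For each piece $B$, branch $\gamma$ and gap annulus, there are a nonzero linear functional $\pi$, a complex number $c_0$, and real numbers $c_1>0$ and $\beta$, with $|\beta|\sim1$, such that
\[
|\pi\gamma(z)-c_0|\sim c_1|z-b|^\beta
\]
for all $z\in B$ in that annulus.
\end{lemma}

\emph{Proof:} Let $S$ be the intersection of the gap annulus with the quadrant containing $B$. If $M\ge2$, the segment joining two points of $B\cap S$ stays in $B\cap\{\rho_i<|z-b|<\rho_{i+1}\}$. So on $B\cap S$ the function $\gamma$ agrees with a single branch defined on $S$.

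Put $\nu=(\deg z)!$ and $z-b=t^\nu$. Then $x$, $\gamma'$ and the $L_j$ continue to single valued functions of $t$ on $t_1<|t|<t_2$, where $t_1^\nu=\rho_i$ and $t_2^\nu=\rho_{i+1}$. Let $f$ be one of the $L_j$. For $2t_1\le|t|\le t_2/2$ we have $\dist(z,Z)\ge|z-b|/2$, so $t\,\partial_tf/f=O(1)$ by Lemma \ref{logder}. Write its Laurent series as $k+\sum_{q\ne0}a_qt^q$. Here $k$ is a winding number, so it is an integer of size $O(1)$. Cauchy's estimates give $|a_q|\lesssim(2/t_2)^q$ and $|a_{-q}|\lesssim(2t_1)^q$ for $q\ge1$. Integrating the series, and setting $\kappa=M^{-1/\nu}$, we find that $f$ is a constant multiple of $t^k(1+O(\kappa))$ over the gap annulus. In particular,
\begin{equation}\label{mono}
\begin{split}
\gamma_1'=L_1&=c(z-b)^{\alpha}(1+O(\kappa)),\\
(\gamma_2'/\gamma_1')'=L_2/L_1^2&=c'(z-b)^{\alpha'}(1+O(\kappa)),
\end{split}
\end{equation}
where $c,c'\ne0$ and $\alpha,\alpha'\in\nu^{-1}\Z$ are $O(1)$.

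These formulas control arguments as well as moduli, so they can be integrated. Suppose $F'=(z-b)^a(1+O(\kappa))$ on $S$, with $a$ real and $|a+1|\sim1$. Then
\begin{equation}\label{prim}
F-\mathrm{const}=(a+1)^{-1}(z-b)^{a+1}(1+O(\kappa))\quad\text{on }S.
\end{equation}
To see this, integrate the error term along a fixed ray, starting from the end of $S$ at which $|z-b|^{a+1}$ is smallest, and then along a circular arc.

If $\alpha\ne-1$, then \eqref{prim} proves the lemma with $\pi\gamma=\gamma_1$, once $\kappa$ is small. Suppose $\alpha=-1$. As $\gamma_2'/\gamma_1'$ is single valued in $t$, the integral of $(\gamma_2'/\gamma_1')'\,dz$ over a circle $|t|=\mathrm{const}$ is zero. By \eqref{mono} this excludes $\alpha'=-1$ for small $\kappa$. We may then apply \eqref{prim} to $\gamma_2'/\gamma_1'$ and multiply by $\gamma_1'$. For some constant $c''$, this gives
\[
\gamma_2'-c''\gamma_1'=cc'(\alpha'+1)^{-1}(z-b)^{\alpha'}(1+O(\kappa)).
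\]
A second use of \eqref{prim} proves the lemma with $\pi\gamma=\gamma_2-c''\gamma_1$. \qed

\section{The Torsion Inequalities}

This section gives two lower bounds for torsion. The first shows that the curve of Section 2 is uniformly admissible on each dyadic scale. The second drives the induction on dimension in Theorem \ref{dec}.

\begin{lemma}\label{whitney}
Suppose that $\dist(z_0,Z)\ge4\sigma>0$, and let $\gamma$ be a branch near $z_0$. There is an invertible affine map $T$ of $\C^d$ such that $u\mapsto T\gamma(z_0+\sigma u)$ is $O(1)$-admissible.
\end{lemma}

\emph{Proof:} Put $L_{-1}=L_0=1$ and $\phi_j=L_{j-2}L_j/L_{j-1}^2$. Write $\operatorname{Wr}$ for a Wronskian. Jacobi's identity for Wronskians gives, by induction on $j$, the classical factorisation
\[
\frac1{\phi_j}\frac d{dz}\cdots\frac1{\phi_1}\frac d{dz}\,y=\frac{\operatorname{Wr}(\gamma_1',\dots,\gamma_{j-1}',y')}{L_j},
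\]
which also underlies the Jacobian formula of \cite{DW,Meade}. For $j=d$, the functions $y$ for which the left side is constant form a space of dimension $d+1$. By the right side, this space is spanned by $1,\gamma_1,\dots,\gamma_d$.

Set $\tilde\phi_j(u)=\phi_j(z_0+\sigma u)/\phi_j(z_0)$ and
\[
\Gamma_j(u)=\int_0^u\tilde\phi_1(u_1)\int_0^{u_1}\tilde\phi_2(u_2)\cdots\int_0^{u_{j-1}}\tilde\phi_j(u_j)\,du_j\cdots du_1 .
\]
In the variable $u$, the functions $1,\Gamma_1,\dots,\Gamma_d$ are another basis of the same space. So $\Gamma(u)=T\gamma(z_0+\sigma u)$ for an invertible affine $T$. By Lemma \ref{logder}, $|\tilde\phi_j|\sim1$ for $|u|\le3$. Thus $\Gamma=O(1)$ on this disc, and Cauchy's estimates bound its derivatives on $[0,1]^2$. Finally,
\[
|L_\Gamma|=\prod_{j=1}^d|\tilde\phi_j|^{d-j+1}\gtrsim1,
\]
as required. \qed

\medskip
From here until the end of Section 4, $\gamma$ is an arbitrary $H$-admissible curve. Let $\gamma_\circ(u)=(u,u^2,\dots,u^d)$. For $z_0\in[0,1]^2$ and $0<\sigma\le1$, let $T$ be the linear map sending $\sigma^j\gamma^{(j)}(z_0)/j!$ to the $j$-th basis vector, and put
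\begin{equation}\label{rescale}
\tilde\gamma(u)=T\big(\gamma(z_0+\sigma u)-\gamma(z_0)\big).
\end{equation}
Then $\|T\|\lesssim\sigma^{-d}$, and $\tilde\gamma$ agrees with $\gamma_\circ$ to order $d$ at $0$. By Taylor's theorem,
\begin{equation}\label{taylor}
|\tilde\gamma^{(j)}(u)-\gamma_\circ^{(j)}(u)|\lesssim\sigma|u|^{d+1-j}\sup_{[0,1]^2}|\gamma^{(d+1)}|\qquad(0\le j\le d+1)
\end{equation}
whenever $z_0+\sigma u\in[0,1]^2$.

Say that $\gamma$ is \emph{$\vartheta$-close} if its first $d+1$ derivatives are within $\vartheta$ of those of $\gamma_\circ$ on $[0,1]^2$. We always take $\vartheta$ sufficiently small in terms of $d$. The constant in \eqref{taylor} then depends only on $d$, so the rescaling of a $\vartheta$-close curve to a dyadic square is $O_d(\vartheta)$-close. For such curves $\gamma_1'$ is near $1$, and if $d\ge2$ the slope $\lambda:=\gamma_2'/\gamma_1'$ has derivative near $2$. Integrating along segments gives
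\begin{equation}\label{bilip}
|\gamma_1(z)-\gamma_1(z')|\sim|z-z'|,\qquad|\lambda(z)-\lambda(z')|\sim|z-z'|.
\end{equation}
A \emph{Whitney pair} is a pair of dyadic squares in $[0,1)^2$ of equal side which do not touch, but whose parents do.

\begin{lemma}\label{proj}
Let $\gamma$ be $\vartheta$-close, let $P,P'$ be a Whitney pair of side $\sigma$, and define $\tilde\gamma$ by \eqref{rescale} with $z_0\in P'$. For $1\le l<d$, let $\Gamma$ consist of the last $l$ components of $\tilde\gamma$. Then $\Gamma$ is an $O(1)$-admissible curve in $\C^l$ on the unit square $(P-z_0)/\sigma$, and $|\Gamma(u)|\lesssim|u|^{d-l+1}$ on $(P'-z_0)/\sigma$.
\end{lemma}

\emph{Proof:} On $(P-z_0)/\sigma$ we have $1\le|u|\le6$. The torsion of $(u^{d-l+1},\dots,u^d)$ is a nonzero constant times $u^{l(d-l)}$. So \eqref{taylor} gives $|L_\Gamma|\gtrsim1$ there, as $\vartheta$ is small. The upper bounds also follow from \eqref{taylor}. \qed

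\section{Application to Decoupling}

We call the data in Theorem \ref{dec} an \emph{$H$-system}. For $\Theta'\subset\Theta$ we write $f_{\Theta'}=\sum_{\theta\in\Theta'}f_\theta$, and $\Theta'\cap Q$ denotes the set of members of $\Theta'$ contained in $Q$.

The change of frequency variable in \eqref{rescale} multiplies all $L^p$ norms by a common factor. It turns the part of an $H$-system inside a dyadic square of side $\sigma\ge\delta$ into an $O(1)$-system, with $\delta/\sigma$ in place of $\delta$. Cut $[0,1)^2$ into $O(1)$ sufficiently small squares, and treat the $O(1)$ larger members of $\Theta$ by the triangle inequality. By \eqref{taylor}, we may then assume that $\gamma$ is $\vartheta$-close.

We need three standard tools. All functions in them are Schwartz functions.

\begin{lemma}\label{orth}
Let $I$ run over disjoint dyadic squares in $[0,1)^2$ of side at least $\rho$. Let $F_I$ have Fourier support within $O(\rho)$ of $\gamma(I)$, and let $U$ have Fourier support in a ball of radius $O(\rho)$. Then $\int|\sum_IF_I|^2|U|^2\lesssim\sum_I\int|F_I|^2|U|^2$.
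\end{lemma}

\emph{Proof:} A disc of radius $O(\rho)$ meets $O(1)$ of the squares. By \eqref{bilip}, the Fourier supports of the $F_IU$ therefore have bounded overlap, and we apply Plancherel's theorem. \qed

\begin{lemma}\label{LP}
Let $2\le p<\infty$, let $\pi:\C^d\to\C^l$ be a linear surjection, and let $c_0\in\C^l$. Suppose that each set $\{\xi:\rho\le|\pi\xi-c_0|\le4\rho\}$, $\rho>0$, meets the Fourier supports of $O(1)$ of the finitely many functions $F_i$. Then $\|\sum_iF_i\|_p\lesssim(\sum_i\|F_i\|_p^2)^{1/2}$.
\end{lemma}

\emph{Proof:} We may assume that $\pi$ is a coordinate projection and $c_0=0$. Let $P_k$ be smooth Littlewood--Paley projections in $\pi\xi$, so that $\|F\|_p\sim\|(\sum_k|P_kF|^2)^{1/2}\|_p$ by \cite[Chapter IV]{Stein}. The hypothesis gives $|P_k\sum_iF_i|^2\lesssim\sum_i|P_kF_i|^2$. Sum in $k$ and use the triangle inequality in $L^{p/2}$. \qed

\medskip
For the third tool, fix on each $\C^l$ a Schwartz function $\psi$ with Fourier support in the unit ball and with no zeros on the closed unit cube. For every Schwartz function $\chi$ and every $q\ge1$ there are $c_m\ge0$ with
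\begin{equation}\label{major}
|\chi(y)|\le\sum_{m\in\Z^{2l}}c_m|\psi(y-m)|^q,\qquad\sum_mc_m<\infty.
\end{equation}

The proof of Lemma \ref{orth}, without $U$, gives Theorem \ref{dec} for $d=1$. So let $d\ge2$, and assume the theorem in all lower dimensions. Let $\eta\in[0,1/2]$ be the infimum of the exponents $\varepsilon>0$ for which \eqref{decineq} holds in dimension $d$ for every $H$. We suppose that $\eta>0$ and seek a contradiction.

Take a system with $\#\Theta=N$ and $\|f_\theta\|_p\le1$ for all $\theta$. Write $X\lsa Y$ if $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$. By the definition of $\eta$, every $\Theta'\subset\Theta$ satisfies
\begin{equation}\label{hyp1}
\|f_{\Theta'}\|_p\lsa(\#\Theta')^{1/2+\eta}.
\end{equation}
Likewise, if $\mathcal Q$ is a family of disjoint dyadic squares, each containing a member of $\Theta$, then
\begin{equation}\label{hyp2}
\Big\|\sum_{Q\in\mathcal Q}f_{\Theta'\cap Q}\Big\|_p\lsa(\#\mathcal Q)^{1/2+\eta}\max_{Q\in\mathcal Q}\|f_{\Theta'\cap Q}\|_p.
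\end{equation}

We next choose some constants, which depend only on $d$ and $\eta$. For $e\in\{0,1\}$, $0\le l<d$ and $h\ge0$, define numbers $v_l^e(h)$ as follows. Put $v_0^0(h)=1$ and $v_0^1(h)=0$. For $1\le l<d$, put $v_l^e(0)=0$ and
\begin{equation}\label{vrec}
v_l^e(h+1)=\frac1l\,v_{d-l}^{1-e}(h)+\frac{d-l}{d-l+1}\,v_{l-1}^e(h).
\end{equation}
Sum this over $e$ and $1\le l<d$. On the right, each $v_m^e(h)$ with $m\ge1$ has total coefficient $\frac1{d-m}+\frac{d-m-1}{d-m}=1$. Hence
\begin{equation}\label{vsum}
\sum_e\sum_{l=1}^{d-1}v_l^e(h)=\frac{d-1}d\,h,
\end{equation}
and in particular $v_l^e(h)\le d^h$. If $v_1^0$ were bounded in $h$, then \eqref{vrec} would bound in turn $v_{d-1}^1,\dots,v_1^1$ and $v_{d-1}^0,\dots,v_1^0$, contrary to \eqref{vsum}. So we can fix $h_0$ with
\[
v_1^0(h_0)\ge12/\eta,\qquad\text{and put}\qquad W=d^{h_0},\quad c=\min\Big(\eta,\frac1{2p}\Big).
\]
For an integer $j\ge2$, set $j'=\lceil p(j+3)/\eta\rceil$ and $\Delta=W\lceil\log_2(dj')\rceil$. Since $\Delta$ grows logarithmically in $j$, we can fix $j$ with $cj\ge\Delta+6$. Finally, let
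\[
R_0=j'+\Delta,\qquad R=R_0+pW+j,\qquad K=N^{1/R}.
\]
We may assume that $K\ge4$, as otherwise $N$ is bounded.

The \emph{mass} of a dyadic square $Q$ is $\mu(Q)=\#(\Theta\cap Q)$. The \emph{ancestors} of $\theta$ are the dyadic squares $Q$ with $\theta\subseteq Q\subseteq[0,1)^2$. We say that $\theta$ is of \emph{Type I} if it has an ancestor $Q\ne[0,1)^2$ whose parent $Q^+$ satisfies $\mu(Q^+)>K\mu(Q)$.

Suppose that $\theta$ is not of Type I, and let $0\le k\le R$. Let $r_k=r_k(\theta)$ be the generation of its largest ancestor of mass at most $NK^{-k}$. We call this ancestor a \emph{level $k$ square}. Distinct level $k$ squares are disjoint, and each satisfies
\begin{equation}\label{mass}
NK^{-k-1}<\mu(Q)\le NK^{-k}.
\end{equation}
So there are at most $K^{k+1}$ of them, and the gaps $g_k:=r_{k+1}-r_k$ are positive. We say that $\theta$ is of \emph{Type II} if, for some $2\le k\le R_0$,
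\begin{equation}\label{plateau}
g_{k+i}\le2g_k\qquad\text{for all }1\le i\le W.
\end{equation}
The remaining squares are of \emph{Type III}. Denote the three families by $\Theta_{\mathrm I}$, $\Theta_{\mathrm{II}}$ and $\Theta_{\mathrm{III}}$. Each obeys a better bound than \eqref{hyp1}. We state these bounds now, and prove them after deducing the theorem.

\begin{lemma}\label{T1}
$\|f_{\Theta_{\mathrm I}}\|_p\lsa N^{1/2+\eta}K^{-\eta}$.
\end{lemma}

\begin{lemma}\label{T2}
$\|f_{\Theta_{\mathrm{II}}}\|_p\lsa N^{1/2+\eta}K^{-1/p}$.
\end{lemma}

\begin{lemma}\label{T3}
$\|f_{\Theta_{\mathrm{III}}}\|_p\lsa N^{1/2+\eta}K^{-1}$.
\end{lemma}

\emph{Proof of Theorem \ref{dec}:} Put $\eta'=\eta-c/R\ge0$. The lemmas give $\|f_\Theta\|_p\lsa N^{1/2+\eta'}\max_\theta\|f_\theta\|_p$ for every system of $N$ squares. Now normalise a system so that $\sum\|f_\theta\|_p^2=1$. The functions of norm at most $1/N$ contribute at most $1$. The others fall into $O(\log N)$ classes with norms in $(a/2,a]$, and such a class has at most $\min(N,4a^{-2})$ members. So $\|f_\Theta\|_p\lsa N^{\eta'}$. Since $\eta'<\eta$ does not depend on $H$, this contradicts the definition of $\eta$. \qed

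\medskip
\emph{Proof of Lemma \ref{T1}:} Consider the maximal squares $Q$ with $\mu(Q^+)>K\mu(Q)>0$. They are disjoint, and the sets $\Theta\cap Q$ partition $\Theta_{\mathrm I}$. At the cost of a factor $O(\log^2N)$, we keep only those with $a\le\mu(Q^+)<2a$ and $a'\le\mu(Q)<2a'$. Here $a'<2a/K$.

Assign $Q$ to the largest dyadic square $P\subseteq[0,1)^2$ of mass less than $2a$ which contains $Q^+$. These squares $P$ are disjoint, and there are at most $N/a$ of them. As $P$ cannot contain two disjoint squares of mass at least $a$, the parents of the squares assigned to $P$ are nested. So they share a point $z_P$.

Suppose that the Fourier support of $f_{\Theta\cap Q}$ contains a point at distance $\sim\rho$ from $\gamma(z_P)$. Then $Q$ has side $\gtrsim\rho+\delta$, and by \eqref{bilip} it lies at distance $O(\rho+\delta)$ from $z_P$. Only $O(1)$ disjoint squares can do this. So Lemma \ref{LP} and \eqref{hyp1} bound the contribution of $P$ by $\lsa(a/a')^{1/2}(a')^{1/2+\eta}$. By \eqref{hyp2}, the total is
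\[
\lsa(N/a)^{1/2+\eta}a^{1/2}(a')^\eta\lesssim N^{1/2+\eta}K^{-\eta},
\]
as claimed. \qed

\medskip
For Type II we need a version of the lower degree decoupling lemma of \cite{GLYZ}. Write $p_l=l(l+1)$.

\begin{lemma}\label{lower}
Let $P,P'$ be a Whitney pair of side $\sigma$, and let $1\le l<d$. Let $\alpha,\beta\in[\delta/\sigma,1]$ satisfy $\beta^{d-l+1}\lesssim\alpha^l$. Let $I$ run over at most $N$ disjoint dyadic squares in $P$ of side at least $\sigma\alpha$, and let $J\subseteq P'$ be a square of side $\sigma\beta$. If $F_I$ and $U$ have Fourier support within $H\delta^d$ of $\gamma(I)$ and $\gamma(J)$ respectively, then
\[
\Big(\int\Big|\sum_IF_I\Big|^{p_l}|U|^{p-p_l}\Big)^{2/p_l}\lsa\sum_I\sup_{y\in\C^d}\Big(\int|F_I|^{p_l}|U(\cdot-y)|^{p-p_l}\Big)^{2/p_l}.
\]
\end{lemma}

\emph{Proof:} Change variables as in \eqref{rescale}, with $z_0\in J$. The neighbourhoods then have width $O((\delta/\sigma)^d)=O(\tau)$, where $\tau:=\alpha^l$. Let $\Gamma$ be as in Lemma \ref{proj}. By that lemma, the last $l$ coordinates are $O(\tau)$ on the Fourier support of $U$. The same is true of $\Omega:=|U|^{p-p_l}$, because $p-p_l$ is even. So $\Omega$ is reproduced by convolution in the last $l$ variables with $\tau^{2l}\chi(\tau\,\cdot)$, for a fixed Schwartz function $\chi$. By \eqref{major}, with $y$ ranging over $\{0\}\times\C^l$,
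\[
\int\Big|\sum_IF_I\Big|^{p_l}\Omega\le\sum_mc_m\int\Omega(x)\int\Big|\sum_IF_I(x+y)\psi(\tau y-m)\Big|^{p_l}\tau^{2l}\,dy\,dx.
\]
As a function of $y$, the term indexed by $I$ has Fourier support within $O(\alpha^l)$ of $\Gamma((I-z_0)/\sigma)$. Apply Theorem \ref{dec} in dimension $l$ to the inner integral, with $\alpha$ in place of $\delta$. Then use the triangle inequality in $L^{p_l/2}$, in the variables $(m,x)$, to bring the sum over $I$ outside. The lemma follows, since $\sum_mc_m\int|\psi(\tau y-m)|^{p_l}\tau^{2l}dy\lesssim1$. \qed

\medskip
\emph{Proof of Lemma \ref{T2}:} Sort the Type II squares by the least $k\ge2$ satisfying \eqref{plateau}, and fix $k$. Fix also a level $k-2$ square $Q$, of mass $\mu$, and let $\Theta'$ be the part of the class contained in $Q$. We will show that
\begin{equation}\label{goal2}
\|f_{\Theta'}\|_p^p\lsa K^{-1}\mu^{p/2+p\eta}.
\end{equation}
There are at most $N/a$ such squares $Q$ with mass in $[a,2a)$. So the lemma then follows from \eqref{hyp2} and a sum over dyadic $a$.

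\emph{Step 1: reduction to a bilinear estimate.} This is a variant of the broad--narrow argument of \cite{BG}. By \eqref{mass}, $Q$ contains at most $K^3$ level $k$ squares $J$. For such a $J$, of generation $r$, consider the $\theta\in\Theta'$ with $r_k(\theta)\le r$. Let $\mathcal N_J$ consist of those contained in a generation $r$ square which equals or touches $J$, and let $\mathcal F_J$ consist of the others. Then $\#\mathcal N_J\le9NK^{-k}$.

At a given point, choose $J$ of smallest side with $|f_{\Theta'\cap J}|\ge|f_{\Theta'}|/(2K^3)$. The strictly smaller level $k$ squares contribute at most $|f_{\Theta'}|/2$, so $|f_{\Theta'}|\le2|f_{\mathcal N_J}|+2|f_{\mathcal F_J}|$. Hence
\begin{equation}\label{broad}
|f_{\Theta'}|^p\lesssim\sum_J|f_{\mathcal N_J}|^p+K^{3(p-2)}\sum_J|f_{\mathcal F_J}|^2|f_{\Theta'\cap J}|^{p-2}.
\end{equation}
Put $Y=\mu/(NK^{-k})$. By \eqref{mass}, $Y>K$ and there are at most $KY$ squares $J$. As $p\ge6$, the integral of the first sum is
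\[
\lsa KY(\mu/Y)^{p/2+p\eta}\le K^{-1}\mu^{p/2+p\eta}.
\]
In the second sum, split $\Theta'\cap J$ among the at most $K^2$ level $k+1$ squares $J'\subset J$. The total loss is at most $K^{3+5(p-2)}\le K^{5p}$. So it suffices to prove, for $\mathcal A_0:=\Theta'\cap J'\neq\varnothing$, that
\[
\int|f_{\mathcal F_J}|^2|f_{\mathcal A_0}|^{p-2}\lsa K^{-6p}\mu^{p/2+p\eta}.
\]

Partition $\mathcal F_J$ into the single squares $\theta$ which are larger than $J$, and the nonempty families $\mathcal F_J\cap I$, where $I$ has generation $r$ and does not touch $J$. By Lemma \ref{orth} with $U=f_{\mathcal A_0}^{(p-2)/2}$, it is enough to show that each part $\mathcal A_1$ satisfies
\begin{equation}\label{bil}
\int|f_{\mathcal A_1}|^2|f_{\mathcal A_0}|^{p-2}\lsa K^{-6p}(\#\mathcal A_1)\,\mu^{(p-2)/2+p\eta}.
\end{equation}
We have $\mu\ge K^{R-R_0}\ge K^{pW}$ and $\eta W\ge12$, so
\begin{equation}\label{single}
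\mu^{-2\eta}\le K^{-p\eta W/2}\le K^{-6p}.
\end{equation}
Thus if $\mathcal A_1$ is a single square, \eqref{bil} follows from H\"older's inequality and \eqref{hyp1}.

\emph{Step 2: the iteration.} Now let $\mathcal A_1=\mathcal F_J\cap I$. There is a Whitney pair $P\supseteq I$, $P'\supseteq J$, of some generation $w\le r$. Write the generation of $J'$ as $w+b$. Then $b\ge g_k(\theta)$ for every $\theta\in\mathcal A_0$.

For $e\in\{0,1\}$, $0\le l<d$ and $t>0$, define
\[
M_l^e(t)=\sup\frac{\int|f_{\Theta_1}|^{p_l}|f_{\Theta_2}|^{p-p_l}}{(\#\Theta_1)^{p_l/2}(\#\Theta_2)^{(p-p_l)/2}\,\mu^{p\eta}}.
\]
The supremum is over nonempty $\Theta_1\subset\mathcal A_{1-e}$ and $\Theta_2\subset\mathcal A_e$, such that the members of $\Theta_2$ lie in one square of generation $w+\lceil tb\rceil$. It is also over all choices of the functions $f_\theta$ with the given Fourier support conditions and $\|f_\theta\|_p\le1$. An empty supremum is $0$. By H\"older's inequality and \eqref{hyp1}, $M_l^e(t)\lsa1$.

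We claim that for $1\le l<d$ and $t'=(d-l+1)t/l$,
\begin{equation}\label{Mrec}
M_l^e(t)\lsa\mu^{-2\eta}+M_{d-l}^{1-e}(t')^{\frac1{d-l+1}}\,M_{l-1}^e(t)^{\frac{d-l}{d-l+1}}.
\end{equation}
Partition $\Theta_1$ by the squares of generation $w+\lceil t'b\rceil$, letting each larger $\theta$ form a part by itself. Apply Lemma \ref{lower} with $\sigma=2^{-w}$, $\beta=2^{-\lceil tb\rceil}$ and $\alpha=\max(2^{-\lceil t'b\rceil},\delta/\sigma)$. The translation in that lemma only replaces the $f_\theta$, $\theta\in\Theta_2$, by another allowed choice. As the cardinalities of the parts add up to $\#\Theta_1$, it suffices to bound the quotient with $\Theta_1$ replaced by one part. For a single square, H\"older's inequality and \eqref{hyp1} give $\mu^{-p_l\eta}\le\mu^{-2\eta}$. For the other parts, we obtain the last term of \eqref{Mrec} from H\"older's inequality and the identity
\[
p_l=\frac1{d-l+1}(p-p_{d-l})+\frac{d-l}{d-l+1}\,p_{l-1}.
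\]

Condition \eqref{plateau} enters through the bound
\begin{equation}\label{M0}
M_0^0(t)\lsa K^{-p\eta t/2}\qquad(0<t\le W).
\end{equation}
To prove it, let $i=\max(0,\lfloor(t-1)/2\rfloor)$. If $t\ge1$, every $\theta\in\mathcal A_0$ has $r_{k+1+i}(\theta)\le w+b+2ib\le w+tb$, so $\#\Theta_2\le NK^{-k-1-i}$. If $t<1$, this bound holds because the members of $\Theta_2$ lie in $J'$. As $\mu>NK^{-k+1}$, we get $\#\Theta_2\le\mu K^{-2-i}\le\mu K^{-t/2}$. Now \eqref{M0} follows from \eqref{hyp1}.

By induction on $h\le h_0$, we obtain
\[
M_l^e(t)\lsa K^{-p\eta t\,v_l^e(h)/2}\qquad\text{whenever }td^h\le W.
\]
Indeed, for $l=0$ or $h=0$ this is \eqref{M0} or the bound $M_l^e(t)\lsa1$. The inductive step follows from \eqref{Mrec} and \eqref{vrec}, since $t'\le dt$ and $t'/(d-l+1)=t/l$. The term $\mu^{-2\eta}$ is absorbed by \eqref{single}, because $t\,v_l^e(h)\le W$. Taking $h=h_0$ gives $M_1^0(1)\lsa K^{-6p}$, which implies \eqref{bil}. \qed

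\medskip
\emph{Proof of Lemma \ref{T3}:} There are at most $K^3$ level $2$ squares. Fix one, and let $\Theta'$ be the family of Type III squares inside it. It suffices to show that
\begin{equation}\label{goal3}
\|f_{\Theta'}\|_p\lsa N^{1/2+\eta}K^{-4}.
\end{equation}
Rescale this square to $[0,1)^2$ and keep the same notation. Masses are unchanged, \eqref{bilip} still holds, and now $r_k=g_2+\dots+g_{k-1}$.

Let $\theta\in\Theta'$ and $3\le k\le j'$. Some gap with index in $[2,k-1]$ is at least $r_k/k$. Since \eqref{plateau} fails at every index in $[2,R_0]$, we can double this gap by increasing the index by at most $W$, and we can do so $\lceil\log_2(dj')\rceil$ times. Therefore
\begin{equation}\label{growth}
r_{k+\Delta}(\theta)\ge d\,r_k(\theta)\qquad(3\le k\le j').
\end{equation}

\emph{Step 1: finding a common scale.} Let $\rho_1<\dots<\rho_m$ be the values of $r_j$ on $\Theta'$, so that $m\le K^{j+1}$. For $\theta\in\Theta'$, the set $\{i:r_j(\theta)\le\rho_i<r_{j'}(\theta)\}$ is a nonempty interval of integers. It has a unique element $i$ of greatest $2$-adic valuation, and we place $\theta$ in the group $\mathcal G_i$. At the cost of a factor $O(\log N)$, we keep only the indices $i$ of one fixed valuation. By considering the two largest terms, we see that
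\begin{equation}\label{groups}
\Big|\sum_if_{\mathcal G_i}\Big|^p\lesssim\sum_i|f_{\mathcal G_i}|^p+m^p\sum_{i<i'}|f_{\mathcal G_i}|^2|f_{\mathcal G_{i'}}|^{p-2}.
\end{equation}

Between $i$ and $i'$ there is an index $i''$ of greater valuation. So $r_{j'}(\theta)\le\rho_{i''}<r_j(\theta')$ for all $\theta\in\mathcal G_i$ and $\theta'\in\mathcal G_{i'}$. Split $\mathcal G_{i'}$ among its at most $K^{j+1}$ level $j$ squares, which have side less than $2^{-\rho_{i''}}$. Then apply Lemma \ref{orth} to the level $j'$ squares $I$ of $\mathcal G_i$, which have side at least $2^{-\rho_{i''}}$. With H\"older's inequality and \eqref{hyp1}, this gives
\begin{align*}
\int|f_{\mathcal G_i}|^2|f_{\mathcal G_{i'}}|^{p-2}&\lsa K^{(j+1)(p-2)}N^{(p-2)(1/2+\eta)}\sum_I\#(\mathcal G_i\cap I)^{1+2\eta}\\
&\le K^{(j+1)(p-2)-2\eta j'}N^{p/2+p\eta}.
\end{align*}
By the choice of $j'$, the last term of \eqref{groups} has integral
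\[
\lsa K^{2p(j+1)-2\eta j'}N^{p/2+p\eta}\le K^{-4p}N^{p/2+p\eta}.
\]
So \eqref{goal3} will follow if each group $\mathcal G=\mathcal G_i$ satisfies
\begin{equation}\label{goal4}
\|f_{\mathcal G}\|_p\lsa(\#\mathcal G)^{1/2}N^\eta K^{-4}.
\end{equation}

\emph{Step 2: a reverse square function estimate.} Let $\rho=\rho_i$. For $\theta\in\mathcal G$, choose $k$ with $r_{k-1}\le\rho<r_k$, so that $j<k\le j'$. By \eqref{growth} and \eqref{mass}, $\theta$ has an ancestor $I$ of generation $d\rho$, and $\mu(I)>NK^{-k-\Delta-1}$. Its ancestor $I^*$ of generation $\rho$ has $NK^{-k}<\mu(I^*)\le NK^{-k+1}$. Thus each $I^*$ contains at most $K^{\Delta+2}$ of the squares $I$.

We may therefore split the squares $I$ into $\lsa K^{\Delta+2}$ families, such that within a family the $I^*$ are distinct and $a\le\#(\mathcal G\cap I)<2a$ for some $a$. Fix one family, with $\nu$ members. Then
\begin{equation}\label{counts}
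\nu\le K^{j'},\qquad a\le NK^{-j},\qquad\nu a\le\#\mathcal G.
\end{equation}
Put $F_I=f_{\mathcal G\cap I}$, $S=\sum_I|F_I|^2$ and $\tau=2^{-d\rho}$. Note that $\tau\ge\delta$.

For $y\in\C^d$, let $\psi_y(x)=\psi(\tau(x-y))$. The Fourier support of $F_I\psi_y$ lies within $O(\tau)$ of $\gamma(z_I)$, where $z_I$ is the centre of $I$. So these functions form an $O(1)$-system for the squares $I^*$, with $2^{-\rho}$ in place of $\delta$. By the definition of $\eta$ and Bernstein's inequality,
\[
\Big\|\sum_IF_I\psi_y\Big\|_p\lsa\nu^\eta\Big(\sum_I\|F_I\psi_y\|_p^2\Big)^{1/2}\lesssim\nu^\eta\tau^{-2d/p}\Big(\tau^{2d}\int S|\psi_y|^2\Big)^{1/2}.
\]
Raise this to the power $p$ and integrate in $y$. Young's inequality then gives
\begin{equation}\label{sq}
\Big\|\sum_IF_I\Big\|_p\lsa\nu^\eta\|S\|_{p/2}^{1/2}.
\end{equation}

\emph{Step 3: high and low frequencies.} Let $\varphi=\delta^{2d}\chi(\delta\,\cdot)$, where $\chi$ is a Schwartz function with $\hat\chi=1$ on a ball about $0$ of large radius $C_0\lesssim1$. Majorise $|\chi|$ by \eqref{major} with $q=2$, and apply Lemma \ref{orth} at scale $\delta$ to the squares $\theta\in\mathcal G\cap I$. This bounds $\big||F_I|^2*\varphi\big|$ by the convolution of $\sum_{\theta\in\mathcal G\cap I}|f_\theta|^2$ with a kernel of integral $O(1)$. Hence
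\begin{equation}\label{low}
\|S*\varphi\|_{p/2}\lesssim\nu a.
\end{equation}

Let $U_I=|F_I|^2-|F_I|^2*\varphi$. A point of its Fourier support has the form $\xi=\gamma(z)-\gamma(z')+O(\delta^2)$, with $z,z'\in I$ and $|\xi|\ge C_0\delta$. If $C_0$ is large, \eqref{bilip} gives $|\xi_1|\sim|z-z'|\gtrsim\delta$. Therefore
\[
|\xi_2-\lambda(z_I)\xi_1|\le\Big|\int_{z'}^z\big(\lambda(u)-\lambda(z_I)\big)\gamma_1'(u)\,du\Big|+O(\delta^2)\le C_1\tau|\xi_1|
\]
for some $C_1\lesssim1$. Take a smooth function $\zeta$ on $\C$ which equals $1$ on the unit disc and vanishes outside its double. Let $T_I$ be the Fourier multiplier with symbol
\[
\zeta\Big(\frac{\xi_2-\lambda(z_I)\xi_1}{C_1\tau\xi_1}\Big),
\]
so that $T_IU_I=U_I$. Each symbol arises by a linear change of variables from $\zeta(\xi_2/\xi_1)$, which is smooth and homogeneous of degree zero on $\C^2\setminus\{0\}$. So the $T_I$ are uniformly bounded on $L^p$, by the Mikhlin multiplier theorem. By \eqref{bilip}, the supports of the symbols have bounded overlap outside a null set.

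It follows that the map $(u_I)\mapsto\sum_IT_Iu_I$ has norm $O(1)$ from $\ell^2(L^2)$ to $L^2$, and norm $O(\nu^{1-1/p})$ from $\ell^p(L^p)$ to $L^p$. Interpolating at $p/2$, and using \eqref{hyp1},
\begin{equation}\label{high}
\Big\|\sum_IU_I\Big\|_{p/2}\lesssim\nu^{1-\frac1{p-2}}\max_I\|U_I\|_{p/2}\lsa\nu^{1-\frac1p}a^{1+2\eta}.
\end{equation}
Combining \eqref{sq}, \eqref{low} and \eqref{high}, we obtain
\[
\Big\|\sum_IF_I\Big\|_p\lsa(\nu a)^{1/2}\big(\nu^\eta+\nu^{\eta-c}a^\eta\big).
\]
By \eqref{counts}, $\nu^{\eta-c}a^\eta=(\nu a)^{\eta-c}a^c\le N^\eta K^{-cj}$. Also $\nu^\eta\le K^{\eta j'}\le N^\eta K^{-cj}$, because $R\ge j'+j$. Summing over the families gives
\[
\|f_{\mathcal G}\|_p\lsa(\#\mathcal G)^{1/2}N^\eta K^{\Delta+2-cj}.
\]
As $cj\ge\Delta+6$, this proves \eqref{goal4}. \qed

\section{Application to Additive Energy}

We now return to the notation of Section 2. The decomposition and Theorem \ref{dec} first give an energy bound for the lifted curve in $\C^d$.

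\begin{lemma}\label{lift}
Let $d\ge2$, let $\gamma$ be one of the lifts on a piece $B$, and let $A'\subset B$ be finite. The number $E$ of solutions of
\[
\gamma(z_1)+\dots+\gamma(z_D)=\gamma(w_1)+\dots+\gamma(w_D),\qquad z_i,w_i\in A',
\]
is at most $C(n,\varepsilon)|A'|^{D+\varepsilon}$.
\end{lemma}

\emph{Proof:} Let $p=2D$. For $z\in A'$, put $f_z(y)=e^{2\pi i\operatorname{Re}(y\cdot\gamma(z))}\phi(y)$, where $\phi$ is a dilate of $\psi$ normalised so that $\|\phi\|_p=1$. We take the Fourier support of $\phi$ as small as we need in terms of $A'$ and $\gamma$. Expanding the even power then gives $\|\sum_zf_z\|_p^p=E$.

Let $b$ be the centre of $B$. By the triangle inequality, we may assume that $A'$ lies in a single dyadic annulus or gap annulus. Put
\[
A_i=\{z\in A':2^i\le|z-b|<2^{i+1}\},\qquad F_i=\sum_{z\in A_i}f_z.
\]
The set $A_i$ meets $O(1)$ squares of a grid of side $2^{i-3}$. Since $\dist(z,Z)=|z-b|$ on $B$, Lemma \ref{whitney} applies to each of these squares. After that normalisation, choose $\delta$ so small that the points of $A_i$ lie in distinct dyadic squares of side $\delta$. The constant in Theorem \ref{dec} does not depend on $\delta$, so
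\[
\|F_i\|_p\le C(n,\varepsilon)|A'|^{\varepsilon/p}|A_i|^{1/2}.
\]
In a dyadic annulus, only $O(1)$ of the $A_i$ are nonempty. In a gap annulus, Lemma \ref{gap} shows that $|\pi\xi-c_0|\sim c_12^{i\beta}$ on the Fourier support of $F_i$, with $|\beta|\sim1$, so Lemma \ref{LP} applies. In both cases $\|\sum_iF_i\|_p\lesssim(\sum_i\|F_i\|_p^2)^{1/2}$, and the lemma follows. \qed

\medskip
\emph{Proof of Theorem \ref{energy}:} For $d=1$ the theorem is the trivial bound $E_s(A)\le|A|^{2s-1}$, so let $d\ge2$. Give $G$ the discrete topology for the moment. Then $E_s(A)^{1/2s}$ is the $L^{2s}$ norm of $\chi\mapsto\sum_{x\in A}\chi(x)$ with respect to the Haar probability measure on the dual group. Hence $E_s(A)\le E_D(A)^{s/D}$ for $s\le D$, and $E_s(A)\le|A|^{2s-2D}E_D(A)$ for $s\ge D$. So it suffices to treat $s=D$.

The same formula shows that $E_D^{1/2D}$ is subadditive over disjoint unions. All but $O(1)$ points of $V$ lie on one of the $O(1)$ sheets $x(B)$. We may therefore assume that $A=x(A')$, where $A'$ is a subset of one piece $B$ and $x=\exp\gamma$ is one branch.

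Consider the set
\[
\Sigma=\Big\{(z,w)\in B^D\times B^D:\ \sum_ix(z_i)=\sum_ix(w_i)\Big\}.
\]
The solutions of $\sum x_i=\sum y_i$ in points of $V^\circ$ lying over $B$ form a tame set. Each sheet over $B$ is open and closed in the preimage of $B$, so $\Sigma$ is homeomorphic to a union of connected components of this tame set. Thus $\Sigma$ has $O(1)$ components.

The function $\sum_i\gamma(z_i)-\sum_i\gamma(w_i)$ is continuous on $\Sigma$, with values in the discrete group $\Lambda$. So it takes only $O(1)$ values there. By the Cauchy--Schwarz inequality, it takes no value more often on $(A')^{2D}$ than it takes the value $0$. Lemma \ref{lift} now gives $E_D(A)\le C(n,\varepsilon)|A|^{D+\varepsilon}$. \qed

\medskip
\emph{Proof of Corollary \ref{cor}:} For (i), embed the surface in its Jacobian, which has dimension $d$ and is generated by the image. By Abel's theorem, two divisors of equal degree are linearly equivalent exactly when they have the same sum there. Pointed curves of genus $d$, with their Jacobians, occur as the fibres of finitely many projective families over bases of finite type. So the complexity is bounded in terms of $d$.

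For (ii), take the curve $t\mapsto(t-a_1,\dots,t-a_d)$ in $(\C^*)^d$. It generates the group, since no nontrivial monomial in the $t-a_j$ is constant. By the Cauchy--Schwarz inequality and the bound for $s=D$, the image of $A$ has at least $c(d,\varepsilon)|A|^{D-\varepsilon}$ distinct $D$-fold products. One of the $d$ coordinates therefore takes at least the $d$-th root of this many values, which is the last assertion of the corollary.

For (iii), embed the field generated by $A$ in $\C$, and take the curve $t\mapsto(t,t^2,\dots,t^d)$ in $\C^d$. \qed

\end{document}
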